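# Mirzakhani's theorem in short intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Mirzakhani's asymptotic for simple closed geodesics holds in every length window $(L,L+h]$ with $h\to\infty$, however slowly. This applies to every closed negatively curved surface, and to every finite-area hyperbolic surface whose space of measured laminations has dimension at least six. The best previous result required $h$ to be a power of $L$.

## 1. Introduction

Let $\Sigma$ be an oriented surface of genus $G$ with $n$ punctures, and put $d=6G-6+2n$. A *metric* on $\Sigma$ will mean a complete hyperbolic metric of finite area or, if $\Sigma$ is closed, any Riemannian metric of negative curvature. Its length function $\ell$ is continuous and homogeneous on the space $\mathcal{ML}$ of measured laminations.

Let $\mathcal O$ be the orbit of an integral simple multicurve under the mapping class group $\mathrm{Mod}$, and put
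$$N(L)=\#\{\gamma\in\mathcal O:\ell(\gamma)\le L\}.$$
By Mirzakhani's work [Mi08], $N(L)\sim cL^d$ with $c>0$. As for primes, the *short interval problem* asks how small $h$ can be in
$$N(L+h)-N(L)\sim c\big((L+h)^d-L^d\big).\tag{1}$$

**Previous results.** Mirzakhani's theorem gives (1) for $h\ge\varepsilon L$. For closed surfaces, Eskin, Mirzakhani and Mohammadi [EMM] proved $N(L)=cL^d+O(L^{d-\kappa_0})$, where the small exponent $\kappa_0>0$ comes from exponential mixing of the Teichmüller flow. This gives (1) when $h/L^{1-\kappa_0}\to\infty$, which to my knowledge is the best known range.

More is known on the once-punctured torus, where $d=2$. There McShane and Rivin [MR] obtained the error term $O(L\log L)$, and Baroni, Fisac and Liu [BFL] count curves of a given word length.

**The new result.** Let $\mu$ be the Thurston measure, normalized as the scaling limit of counting measure on the set $\mathcal{ML}(\mathbb Z)$ of integral multicurves. For $E\subset\mathcal{PML}$ put $m(E)=\mu\{v:[v]\in E,\ \ell(v)\le1\}$. Let $\rho$ be the density of $\mathcal O$ in $\mathcal{ML}(\mathbb Z)$, so that $c=\rho\,m(\mathcal{PML})$.

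**Theorem 1.** *Let $d\ge6$, and fix a metric and an orbit $\mathcal O$.*

(a) *For every $\varepsilon>0$ there is $h_0$ such that, for all $L\ge h_0$ and all $h\ge h_0$,*
$$\left|\frac{N(L+h)-N(L)}{c\,((L+h)^d-L^d)}-1\right|\le\varepsilon .$$

(b) *If $h\to\infty$ and $h/L\to0$, then for every continuous function $b$ on $\mathcal{PML}$,*
$$\sum_{\gamma\in\mathcal O,\ L<\ell(\gamma)\le L+h}b(\gamma)=\Big(d\rho\int b\,dm+o(1)\Big)hL^{d-1}.$$

Thus windows of a fixed large length already contain the expected number of geodesics, to any prescribed relative accuracy. There are no exceptional metrics and no averaging over $L$. For example, in genus two the ratio $1:48$ of separating to non-separating simple closed geodesics holds asymptotically in $(L,L+\log\log L]$.

We do not obtain an exact asymptotic for fixed $h$, nor treat $d\le4$. We also do not improve the error term for $N(L)$. To deduce (a) by differencing, one would need the error term $O(L^{d-1})$.

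**Method.** The starting point is the idea used by Arana-Herrera [AH] to count square-tiled surfaces; see also [DGZZ]. The Hubbard–Masur map turns a pair of laminations into a flat surface, and their intersection number into its area. The mapping class group acts properly on such pairs, and Mirzakhani's equidistribution theorem can be applied to one member of the pair.

Our problem involves only one lamination, so we manufacture a second. We write $\gamma=gy$, where $g$ is a mapping class of size a small power of $L$. Up to an exponentially small error, $\ell(gy)$ is the intersection number of $y$ with a lamination $x_g$ (§3). In period coordinates this is a bilinear form.

We estimate the resulting bilinear sum by Linnik's dispersion method [Li] (§5). Factoring orbit elements to create bilinear sums is familiar from Bourgain and Kontorovich [BK]. Reaching every $h\to\infty$ requires an incidence bound of Szemerédi–Trotter type (§4), whose proof uses the device of counting close pairs from Solymosi and Vu [SV].

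## 2. Preliminaries

We use the following known results. Cones never contain $0$, and functions on $\mathcal{PML}$ are identified with functions homogeneous of degree zero.

**(F1)** [HM, GM] A pair $(u,v)$ *fills* if $i(u,z)+i(v,z)>0$ for all $z\neq0$. Filling pairs correspond, homeomorphically and equivariantly, to the marked quadratic differentials $q(u,v)$ with horizontal lamination $u$ and vertical lamination $v$. The area is $i(u,v)$. In particular $\mathrm{Mod}$ acts properly discontinuously on filling pairs.

**(F2)** [Ma, Ve, FLP] On filling pairs with $i(u,v)=1$, modulo $\mathrm{Mod}$, the measure $\mu\times\mu$ induces a finite measure of full support. The flow $(u,v)\mapsto(e^{-t}u,e^tv)$ preserves it and is ergodic. Almost every $\lambda$ is *uniquely ergodic*, meaning here that $i(\lambda,z)=0$ only for multiples $z$ of $\lambda$. The action of $\mathrm{Mod}$ on $\mathcal{PML}$ is minimal.

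**(F3)** [Mi08, Theorem 1.3] The $\mathrm{Mod}$-invariant function $f=1_{\mathcal O}-\rho$ on $\mathcal{ML}(\mathbb Z)$ satisfies $Y^{-d}\sum_y f(y)F(y/Y)\to0$ as $Y\to\infty$, for every $F\in C_c(\mathcal{ML})$.

**(F4)** [Mi04, Theorem A.1; EMM, §5] The function $\ell$ is convex on the cone of weights of a birecurrent train track. (The cusped case follows from the closed case. Open the cusps into boundary geodesics, double, extend the track to a maximal one [PH, §1.4], and let the boundary lengths tend to zero.)

### A product chart

Choose uniquely ergodic $u_0,v_0$ with $i(u_0,v_0)=1$ such that $q(u_0,v_0)$ has simple zeros, a simple pole at each puncture, and no horizontal or vertical saddle connection. Almost every pair will do.

Take an $L^\infty$-Delaunay triangulation of this surface [Fr, §3]. Each edge is the diagonal of an immersed rectangle with horizontal and vertical sides, whose only singular points are the ends of the edge. This property persists under small deformations, and under separate rescaling of heights and widths.

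The widths of the edges are weights on the dual maximal birecurrent train track, and give coordinates for $v$. Likewise the heights give coordinates for $u$. These are the real and imaginary parts of period coordinates, and area is a nondegenerate symplectic pairing between them.

Use a basis of the lattice of integer widths for $v$, and the dual basis for $u$. We obtain small open convex cones $U\ni u_0$ and $V\ni v_0$ in $\mathbb R^d$, identified with open cones in $\mathcal{ML}$, with these properties:

* On $V$, the measure $\mu$ is Lebesgue measure, and $\mathcal{ML}(\mathbb Z)\cap V=\mathbb Z^d\cap V$.
* Every $(u,v)\in\overline U\times\overline V$ fills, and $i(u,v)=u\cdot v\asymp|u||v|$.
* These surfaces $q(u,v)$ share the triangulation above, and its edges have height $\asymp|u|$.
* The unit vectors of $U$ form a set of diameter at most $1/2$.

Fix an open cone $V_1\ni v_0$ with $\overline{V_1}\subset V$. By unique ergodicity and compactness of $\mathcal{PML}$, there are $\varepsilon_1>0$ and open cones $u_0\in U_0\subset U$ and $v_0\in V_0\subset V_1$ such that, for $z\ne0$,
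$$\begin{aligned}i(z,u)\le\varepsilon_1|u|\ell(z)\ \text{ for some }u\in U_0&\ \Longrightarrow\ z\in U,\\ i(z,v)\le\varepsilon_1|v|\ell(z)\ \text{ for some }v\in V_0&\ \Longrightarrow\ z\in V_1.\end{aligned}\tag{2}$$
Changing the metric only changes $\varepsilon_1$.

### Counting all multicurves

From now on, limits are taken along a sequence with $h\to\infty$ and $h/L\to0$. Fix $\varphi\in C_c^\infty(\mathbb R)$ with $\varphi\ge0$, and put
$$\varphi_h(t)=h^{-1}\varphi\big((t-L)/h\big).$$
Implied constants may depend on the metric, the chart and fixed test functions.

**Lemma 2.** *Let $F=F_L$ be uniformly bounded continuous functions on $\mathcal{PML}$, supported in $\overline{V_1}$. Suppose their oscillation on unit cubes at distance $\asymp L$ from $0$ tends uniformly to zero. Then*
$$\sum_{\gamma\in\mathcal{ML}(\mathbb Z)}F(\gamma)\varphi_h(\ell(\gamma))=\Big(d\int\varphi\int F\,dm+o(1)\Big)L^{d-1}.$$
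*The same holds for any fixed continuous $F$ on $\mathcal{PML}$.*

*Proof.* By (F4), $\ell$ is Lipschitz on a cone neighborhood of $\overline{V_1}$. So the summand oscillates by $o(1/h)$ on each unit cube, and the cubes meeting its support have total volume $O(hL^{d-1})$. Replace the sum by an integral and use polar coordinates. For the last assertion, use a partition of unity subordinate to translates of $V_1$. These cover $\mathcal{PML}$ by minimality. ∎

## 3. Length as an intersection number

Suppose $g\in\mathrm{Mod}$ satisfies $gV\subset V$ and $g^{-1}U\subset U$. Then $g$ maps the connected open set $g^{-1}U\times V$ into $U\times V$ by a change of period coordinates. Hence it acts on $V$ by a matrix $A_g$ preserving a fixed symplectic form. Since $g$ preserves intersection numbers, $g^{-1}$ acts on $U$ by $A_g^{\mathsf t}$.

For $u\in U$ and $v\in V$, the number $u\cdot A_gv$ is comparable to both $|u||A_gv|$ and $|A_g^{\mathsf t}u||v|$. As $V$ contains a basis and $A_g$ is symplectic,
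$$|A_gv|\asymp\|A_g\||v|,\quad |A_g^{\mathsf t}u|\asymp\|A_g\||u|,\quad \|A_g^{-1}\|\asymp\|A_g\|,\quad\det A_g=1.\tag{3}$$

For a constant $C_0$, fixed in §6, and large $T$, define
$$\mathcal G(T)=\{g: gV\subset V_1,\ g^{-1}U\subset U,\ C_0^{-1}T\le\|A_g\|\le C_0T\},\qquad P=T^d.$$

Call $\ell$ *adapted* if all subgradients of $\ell|_V$ at points of $\overline{V_1}$ lie in $U$. These subgradients form a compact set, so some $\varepsilon_0$-neighborhood of that set then lies in $U$. **We assume that $\ell$ is adapted until §6.2.**

For $g\in\mathcal G(T)$, choose a subgradient $\xi_g$ of $\ell$ at $gv_0$, and put
$$x_g=A_g^{\mathsf t}\xi_g\in U,\qquad p_g=x_g/|x_g|.$$
By (3), $|x_g|\asymp T$.

**Lemma 3.** *There is $c_1>0$ such that $\ell(gy)=x_g\cdot y+O(e^{-c_1T}|y|)$ for all $g\in\mathcal G(T)$ and $y\in V$.*

*Proof.* Fix a simple closed curve $\alpha\in U$. Then $\alpha'=g^{-1}\alpha$ lies in $U$ and $|\alpha'|\asymp T$. Give $\Sigma$ the metric pulled back by $g$. In the universal cover, distinct geodesic lifts of $\alpha'$ are at distance at least some $c_0>0$, independent of $g$.

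Let $y\in V\cap\mathbb Z^d$. On $q(\alpha',y)$, realize $\alpha'$ by a nonsingular horizontal leaf and $y$ by nonsingular vertical leaves. The position of $\alpha'$ relative to the triangulation is determined by the heights, so it does not depend on $y$.

Each lifted edge $e$ is crossed $\gg T$ times by lifts of $\alpha'$. Since $e$ spans a rectangle, every vertical leaf crossing $e$ crosses all these lifts. Horizontal and vertical leaves form no bigons. So these lifts are distinct, they are linearly ordered by separation, and the crossings persist for geodesic representatives.

The geodesics of the two outermost lifts are therefore at distance $\gg T$. Let $\nu_e:[-1,1]\to\widetilde\Sigma$ be the middle segment of their common perpendicular, oriented according to the direction in which $e$ is crossed.

Let $\lambda$ be the unit speed geodesic representing a lifted leaf of $y$ that crosses $e$. It crosses both outermost geodesics. As the curvature is bounded above by a negative constant, $\lambda$ passes within bounded distance of both ends of the perpendicular, and hence exponentially close to its middle. If $\lambda(t_e)$ is the point nearest to $\nu_e(0)$, then
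$$\operatorname{dist}(\lambda(t_e+t),\nu_e(t))\ll\epsilon:=e^{-c_1T}\qquad(|t|\le1).$$

Suppose the leaf crosses $e$ and $e'$ consecutively, and put $s=t_{e'}-t_e$. Then
$$|s+t|=\operatorname{dist}(\nu_e(0),\nu_{e'}(t))+O(\epsilon)\qquad(|t|\le1).$$
The cases $t=0,\pm1$ determine the signed number $s$ up to $O(\epsilon)$. So, up to $O(\epsilon)$, the number $s$ depends only on $g$ and on the corner of the triangle that the leaf cuts off. It is unchanged by reversing the leaf.

Summing $s$ over one period of each leaf of $y$ gives $\ell(gy)$. The number of passages through a corner is either zero or the width of the narrower of its two edges, so it is linear in $y$. Hence there is a vector $x'$ with $\ell(gy)=x'\cdot y+O(\epsilon|y|)$ on $V\cap\mathbb Z^d$. By homogeneity and continuity this holds on $V$.

Finally, $x_g$ is a subgradient of $y\mapsto\ell(gy)$ at $v_0$. Thus $(x_g-x')\cdot(y-v_0)\le O(\epsilon)$ for all $y$ in a fixed ball about $v_0$, which gives $|x_g-x'|\ll\epsilon$. ∎

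**Lemma 4.** *As $g$ ranges over $\mathcal G(T)$, the cones $gV$ have bounded overlap, and so do the cones $g^{-1}U$. For all $z\in\mathbb R^d$ and $T^{-2}\le\theta\le1$,*
$$\#\{g\in\mathcal G(T):|p_g-z|\le\theta\}\ll P\theta^{d/2}.\tag{4}$$

*Proof.* If a unit vector $v$ lies in $gV$, then by (3) both $(u_0/T,Tv)$ and its image under $g^{-1}$ are filling pairs, and this image lies in a fixed compact set of filling pairs. For two such elements $g,g'$, the element $g'^{-1}g$ maps that compact set to a set meeting it. By (F1) there are $O(1)$ such $g$. If a unit vector $u$ lies in $g^{-1}U$, argue in the same way with $g(Tu,v_0/T)$.

The cone $g^{-1}U$ contains the ellipsoid $p_g+|x_g|^{-1}A_g^{\mathsf t}B(0,\varepsilon_0)$. By (3), its semiaxes satisfy $T^{-2}\ll a_j\ll1$ and $\prod a_j\asymp T^{-d}$.

Write $\theta=T^{-2\tau}$ with $0\le\tau\le1$. Then $\min(a_j,\theta)\gg\theta a_j^{1-\tau}$. So the part of the ellipsoid in $B(p_g,\theta)$ has volume
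$$\gg\theta^dT^{-d(1-\tau)}=\theta^{d/2}/P.$$
For the $g$ counted in (4), these sets lie in $B(z,2\theta)$ and have bounded overlap. Comparing volumes proves (4). ∎

In particular $\#\mathcal G(T)\ll P$. Taking $\theta=T^{-2}$ and colouring greedily, we can split $\mathcal G(T)$ into $O(1)$ classes, in each of which the points $p_g$ are $T^{-2}$-separated.

## 4. An incidence estimate

Put $\sigma=T^{-4.7}$. The next proposition bounds the number of integer vectors that are nearly coplanar with two of our points.

**Proposition 5.** *Let $d\ge6$ and let $T$ be large. Let $\mathcal P$ be a $T^{-2}$-separated set of unit vectors in $\mathbb R^d$ of diameter at most $1/2$. Suppose that each ball of radius $\theta\in[T^{-2},1]$ contains $O(P\theta^{d/2})$ of them. Then, for $0<K\le T^{1.01}$,*
$$\sum_{p\ne p'\in\mathcal P}\frac{\#\{k\in\mathbb Z^d:0<|k|\le K,\ |p\wedge p'\wedge k|\le\sigma\}}{|p-p'|}\ll\Big(\frac KT\Big)^2P^2.$$

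*Proof.* Write $\kappa=K/T$ and $\theta_0=T^{-4/3}$. For dyadic $\theta\le1$ and $k\neq0$, define
$$S_k(\theta)=\#\{(p,p'):\theta/2<|p-p'|\le\theta,\ |p\wedge p'\wedge k|\le\sigma/\theta\},$$
$$S_k^{\le}(\theta)=\sum_{\theta'\le\theta\text{ dyadic}}S_k(\theta'),\qquad S(K,\theta)=\sum_{0<|k|\le K}S_k(\theta).$$
Let $M$ be the least number such that
$$S(K,\theta)\le M\kappa^2\theta^{3/2}P^2\quad\text{for all }K\le T^{1.01}\text{ and all }\theta.$$
It is finite, since $S$ vanishes when $K<1$ or $\theta<T^{-2}$. We show that $M\ll1$. Dividing by $\theta$ and summing over dyadic $\theta$ then proves the proposition.

There are $O(P^2\theta^3)$ pairs at distance at most $\theta$. For a pair counted by $S_k(\theta)$, the vector $k$ lies within $O(\sigma/\theta^2)$ of the plane spanned by $p,p'$.

**Step 1: $\theta\le\theta_0$.** We may assume $K\geq 1$ and $\theta\ge T^{-2}$, so that $\sigma/\theta^2\le1$. Each pair then admits $O(K^2)$ vectors $k$. Hence
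$$S(K,\theta)\ll K^2\theta^3P^2\le\kappa^2\theta^{3/2}P^2.$$

**Step 2: passing to closer pairs.** Let $R_0$ be a large dyadic constant, chosen at the end. Implied constants are independent of $R_0$, and $T$ is large in terms of it. We claim that, for $\theta>\theta_0$ and each $k\ne0$,
$$S_k(\theta)\ll R_0P+\sum_{R\ge R_0\text{ dyadic}}R^{5/4}S_k^{\le}(\theta/R).\tag{5}$$

Let $\pi$ be orthogonal projection to $k^\perp$. Put $r(p)=|\pi p|$ and $\delta=\sigma/(\theta|k|)\le\sigma/\theta_0$. The wedge condition in $S_k(\theta)$ reads $|\pi p\wedge\pi p'|\le\delta$. For dyadic $R\geq 1$, distinct points satisfying
$$|p-p'|\le\theta/R,\qquad|\pi p\wedge\pi p'|\le R\delta\tag{6}$$
are counted by $S_k^\le(\theta/R)$.

By symmetry we need only count pairs with $r(p')\le r(p)$. For these, $r(p)\asymp\max(r(p'),\theta)$. Indeed $r(p)\le r(p')+\theta$. Also, if $r(p)\le\theta/10$, both points would be within $\theta/5$ of the same one of $\pm k/|k|$, contradicting $|p-p'|>\theta/2$.

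*Pairs with $r(p')\le\theta_0$.* There are $O(1)$ points with $r(p')\le T^{-2}$, and they contribute $O(P)$ pairs. There are $O(P\theta_0^{d/2})$ other choices of $p'$. For each, $p$ lies within $\delta T^2\le\theta_0$ of the plane spanned by $k,p'$, which leaves $O(P\theta_0^{d/2-1})$ choices. Their total is $O(P^2\theta_0^{d-1})=O(P)$.

*The remaining pairs.* Suppose $r/2<r(p')\le r$ with $r\ge\theta_0$ dyadic, and put $\bar r=\max(r,\theta)$. The lines through $\pi p$ and $\pi p'$ make an angle $O(\delta/(r\bar r))$.

Partition the projective space of $k^\perp$ into regular cells $I$, of diameter a small constant times $\delta/(r\bar r)$. Each cell is within that angle of $O(1)$ cells. Among the points with $[\pi p]\in I$, let $\mathcal A_I$ consist of those with $r(p)\asymp\bar r$, and $\mathcal B_I$ of those with $r/2<r(p)\le r$. Then:

* Two points of $\mathcal A_I$ satisfy $|\pi p\wedge\pi p'|\le\delta\bar r/r$.
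* Two points of $\mathcal B_I$ satisfy $|\pi p\wedge\pi p'|\le\delta$.
* Both sets lie within $O(\delta/r)=o(\theta_0)$ of a great circle through $\pm k/|k|$.

We use Cauchy–Schwarz in the following form. If a set $Z$ is cut into $O(j)$ pieces, then
$$|Z|^2\ll j\,\big(|Z|+\#\{\text{ordered pairs of distinct points in a common piece}\}\big).\tag{7}$$

If $r>\theta$, then $\mathcal B_I\subset\mathcal A_I$. Cut each $\mathcal A_I$ along its circle into blocks of length $\theta$. Each block is paired with $O(1)$ blocks, so the number of pairs is $\ll\sum_Z|Z|^2$, summed over blocks. Cut each block into $O(R_0)$ pieces of diameter at most $\theta/R_0$. By (6) and (7), all $r>\theta$ together contribute
$$\ll R_0\big(P+S_k^\le(\theta/R_0)\big),$$
since each point belongs to $O(1)$ of the sets $\mathcal A_I$ as $r$ and $I$ vary.

If $r=\theta/R$ with $R\ge1$, the number of pairs is
$$\ll\sum_I\big(R^{-5/4}|\mathcal A_I|^2+R^{5/4}|\mathcal B_I|^2\big).$$
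Put $R'=\max(R,R_0)$. The sets $\mathcal A_I$ and $\mathcal B_I$ lie within $O(\theta)$ and $O(\theta/R)$ of $\pm k/|k|$, respectively. Since $\theta/R'\ge\theta_0/R_0$, we can cut them into $O(R')$ and $O(R'/R)$ pieces of diameter at most $\theta/R'$. Also $\sum_I|\mathcal A_I|\ll P$ and $\sum_I|\mathcal B_I|\ll PR^{-3}$. By (6) and (7), the contribution is
$$\ll R^{-5/4}R'P+R^{1/4}R'\,S_k^\le(\theta/R').$$
Summing over dyadic $R\ge1$ proves (5).

**Step 3: $\theta>\theta_0$ and $\kappa^2\le\theta$.** Sum (5) over $0<|k|\le K$. We have $K^dP=\kappa^dP^2\le\kappa^2\theta^{3/2}P^2$. By the definition of $M$,
$$S(K,\theta)\ll\big(R_0+R_0^{-1/4}M\big)\kappa^2\theta^{3/2}P^2.\tag{8}$$

**Step 4: $\theta_0<\theta<\kappa^2$.** Fix a pair with $\theta/2<|p-p'|\le\theta$, and consider the symmetric convex body
$$D_K=\{k\in\mathbb R^d:|k|\le K,\ |p\wedge p'\wedge k|\le\sigma/\theta\}.$$
Any three of its vectors satisfy
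$$|k_1\wedge k_2\wedge k_3|\ll K^2\sigma/\theta_0^2\le T^{2.02-4.7+8/3}=o(1).$$
So its integer points lie in a plane $\Pi$ through $0$.

Put $K_1=T\sqrt\theta$ and $j=K/K_1>1$. The planar convex set $D_K\cap\Pi$ is covered by $O(j^2)$ translates of $(2j)^{-1}(D_K\cap\Pi)$. Differences of points in one translate lie in $D_{K_1}$. Hence $\#(D_K\cap\mathbb Z^d)\ll j^2\,\#(D_{K_1}\cap\mathbb Z^d)$. Summing over pairs, and accounting for the vector $0$, gives
$$S(K,\theta)\ll\frac{\kappa^2}{\theta}\big(P^2\theta^3+S(K_1,\theta)\big).$$
Step 3 applies to $K_1$, and so (8) holds in this case too.

Altogether $M\le C(R_0+R_0^{-1/4}M)$, with $C$ independent of $R_0$. Taking $R_0\ge(2C)^4$ gives $M\ll1$. ∎

## 5. The bilinear estimate

Fix a nonzero smooth function $w\ge0$, homogeneous of degree zero and supported in a closed subcone of $V$.

**Proposition 6.** *Uniformly for $T^{5.8}\le L\le T^{5.9}$ and bounded real coefficients $\beta_g$,*
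$$\sum_{g\in\mathcal G(T)}\beta_g\sum_{y\in V\cap\mathbb Z^d}f(y)\,w(y)\,\varphi_h(\ell(gy))=o(L^{d-1}).$$

*Proof.* We may restrict to one class in which the $p_g$ are $T^{-2}$-separated. Put $Y=L/T\ge T^{4.8}$, so that $PY^d=L^d$.

By (3), nonzero terms have $|y|\asymp Y$. So we may replace $w(y)$ by $w_1(y/Y)$, for a fixed nonnegative $w_1\in C_c^\infty(V)$. By Lemma 3, we may then replace $\ell(gy)$ by $x_g\cdot y$ at a negligible cost.

Fix $\eta\in(0,1)$, put $H=\eta L$, and write $\varphi_h=\varphi_H+\psi$. Implied constants below are independent of $\eta$, while the rates in the terms $o(1)$ may depend on it.

**The long window.** The functions $v\mapsto w_1(v)\varphi\big((T^{-1}x_g\cdot v-1)/\eta\big)$ are uniformly bounded, equicontinuous, and supported in a fixed compact set. So (F3) applies to them uniformly, and $\varphi_H$ contributes $o(PY^d/H)=o(L^{d-1})$.

**Dispersion.** By Cauchy–Schwarz, $\psi$ contributes $O(Y^{d/2}\mathcal D^{1/2})$, where
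$$\mathcal D=\sum_yw_1(y/Y)\Big(\sum_g\beta_g\psi(x_g\cdot y)\Big)^2\ll\sum_{g,g'}|J(g,g')|,$$
$$J(g,g')=\sum_{y\in\mathbb Z^d}w_1(y/Y)\,\psi(x_g\cdot y)\,\psi(x_{g'}\cdot y).$$
We claim that
$$\mathcal D\ll\big(\eta+h^{-2}+o(1)\big)\,Y^dP^2L^{-2}.\tag{9}$$
This bounds the whole sum by $O\big((\eta^{1/2}+o(1))L^{d-1}\big)$. Letting $\eta\to0$ then finishes the proof.

*Diagonal terms.* If $\varphi_h(x_g\cdot y)\ne0$, then $gy\in V_1$ has length $L+O(h)$. By Lemma 2 and the bounded overlap of the cones $gV$, there are $O(hL^{d-1})$ such pairs $(g,y)$. Thus
$$\sum_gJ(g,g)\ll L^{d-1}/h+L^d/H^2.$$
Since $L=o(P)$, this is $o(PL^{d-2})=o(Y^dP^2L^{-2})$.

*Off-diagonal terms.* Write $x=x_g$, $x'=x_{g'}$ and $\theta=|p_g-p_{g'}|$, so that $|x\wedge x'|\asymp T^2\theta$. Poisson summation gives
$$J(g,g')=Y^d\sum_{k\in\mathbb Z^d}\iint\widehat\psi(s)\,\widehat\psi(t)\,\widehat{w_1}\big(Y(k-sx-tx')\big)\,ds\,dt.$$
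Here $|\widehat\psi(s)|=|\widehat\varphi(hs)-\widehat\varphi(Hs)|$. Eventually $h\le H$, and then for every $B>0$,
$$|\widehat\psi(s)|\ll H|s|,\qquad|\widehat\psi(s)|\ll_B(1+h|s|)^{-B}.\tag{10}$$
The substitution $z=Y(sx+tx')$ has Jacobian $\asymp L^2\theta$. So, for every $k$,
$$\iint\big|\widehat{w_1}(Y(k-sx-tx'))\big|\,ds\,dt\ll\frac1{L^2\theta}.\tag{11}$$

For $k=0$, use the first bound in (10) together with $|s|\ll|z|/(L\theta)$. The integral is then $O(\eta L^{-2}\theta^{-2})$. By (4) and $d\ge6$, we have $\sum_{g\ne g'}\theta^{-2}\ll P^2$. So these terms contribute $O(\eta Y^dP^2L^{-2})$.

For $k\ne0$, divide the $(s,t)$-plane into the region $h\max(|s|,|t|)\le1$, indexed by $j=0$, and the regions $2^{j-1}<h\max(|s|,|t|)\le2^j$ for $j\ge1$. Two parts contribute $O_B(T^{-B})$ for every $B$:

* the regions with $2^j>T^{0.005}$, by (10);
* the part where $|k-sx-tx'|>\sigma$, because $Y\sigma\ge T^{0.1}$ and $\widehat{w_1}$ decays rapidly.

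In what remains of region $j$,
$$0<|k|\le K_j:=C2^jT/h\le T^{1.01},\qquad|p_g\wedge p_{g'}\wedge k|\le\sigma,\qquad|\widehat\psi(s)\widehat\psi(t)|\ll2^{-3j}.$$
By (11) and Proposition 5, the total contribution is
$$\ll Y^dL^{-2}\sum_{j\ge0}2^{-3j}(K_j/T)^2P^2\ll h^{-2}Y^dP^2L^{-2}.$$
This proves (9). ∎

## 6. Proof of Theorem 1

We shall prove that, for every continuous $b$ on $\mathcal{PML}$,
$$\sum_{\gamma\in\mathcal{ML}(\mathbb Z)}f(\gamma)\,b(\gamma)\,\varphi_h(\ell(\gamma))=o(L^{d-1}).\tag{12}$$

By (F2), Birkhoff's theorem and Fubini's theorem, we can fix $u_*\in U$ such that, for almost every $v$, the forward orbit of $(u_*,v/i(u_*,v))$ is equidistributed modulo $\mathrm{Mod}$.

### 6.1. The local statement

We first prove (12) when $\ell$ is adapted and the support of $b$ lies in $V_0$.

Choose a nonnegative $a\in C_c(U_0)$ such that
$$\Psi(u,v)=\sum_{g\in\mathrm{Mod}}a(g^{-1}u)\,w(g^{-1}v)$$
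has mean one on the unit area pairs modulo $\mathrm{Mod}$. It is continuous and compactly supported there. Let $\mathbb E_T$ denote the average over $T\in[L^{1/5.9},L^{1/5.8}]$ with respect to $dT/T$. Since $w$ is homogeneous, equidistribution gives
$$\mathbb E_T\sum_{g\in\mathrm{Mod}}a(g^{-1}u_*/T)\,w(g^{-1}v)\longrightarrow1\quad\text{for almost every }v.\tag{13}$$

*For $v\in V_0$ and large $T$, only elements of $\mathcal G(T)$ contribute to (13).* To see this, let $|v|=1$, and for a contributing $g$ put $u'=g^{-1}u_*/T\in\operatorname{supp}a$ and $v'=Tg^{-1}v\in V$. Since $u'\cdot v'=u_*\cdot v$, we have $|v'|\asymp1$. For unit vectors $z\in V$,
$$i(gz,v)=i(z,v')/T\ll1/T,\qquad\ell(gz)\gg i(gz,u_*)=Tu'\cdot z\gg T.$$
For unit vectors $z\in U$,
$$i(g^{-1}z,u')=i(z,u_*)/T\ll1/T,\qquad\ell(g^{-1}z)\gg i(g^{-1}z,v')=Tz\cdot v\gg T.$$
By (2), $gV\subset V_1$ and $g^{-1}U\subset U$. Finally $A_g^{\mathsf t}u_*=Tu'$ gives $\|A_g\|\asymp T$. This fixes the constant $C_0$.

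Now define
$$W_L(v)=\mathbb E_T\sum_{g\in\mathcal G(T)}a(g^{-1}u_*/T)\,b(gv_0)\,w(g^{-1}v).$$
Substituting $\gamma=gy$ and using $f(gy)=f(y)$, Proposition 6 gives
$$\sum_\gamma f(\gamma)\,W_L(\gamma)\,\varphi_h(\ell(\gamma))=o(L^{d-1}).\tag{14}$$

The functions $W_L$ are homogeneous of degree zero and supported in $\overline{V_1}$. They are uniformly bounded by Lemma 4. By (3) and bounded overlap, their gradients at points with $|v|\asymp L$ are $O(T^2/L)=o(1)$.

Moreover $W_L\to b$ almost everywhere. Indeed, let $v\in V$ be a uniquely ergodic unit vector. If $g\in\mathcal G(T)$ and $v\in gV$, then $i(gv_0,v)\ll1/T$ and $|gv_0|\asymp T$. So $[gv_0]\to[v]$, uniformly over these $g$, and we may replace $b(gv_0)$ by $b(v)$ with error $o(1)$. If $v\notin V_0$ then $b(v)=0$. If $v\in V_0$, apply (13).

Hence $\int|W_L-b|\,dm\to0$. Lemma 2, applied to $F=|W_L-b|$, lets us replace $W_L$ by $b$ in (14). This proves the local statement.

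### 6.2. Arbitrary metrics

Now let $\ell$ be the length function of any metric. Let $\Omega$ be the union of the cones $gV_0$ over all $g\in\mathrm{Mod}$ for which $\ell\circ g$ is adapted. We claim that the open cone $\Omega$ has full measure.

Take a uniquely ergodic $\lambda$, normalized by $i(u_*,\lambda)=1$, for which the forward orbit of $(u_*,\lambda)$ is equidistributed. There are $T_j\to\infty$ and $g_j\in\mathrm{Mod}$ with
$$g_j^{-1}(u_*/T_j,\ T_j\lambda)\longrightarrow(u_0,v_0).$$
For $z\in V$, the laminations $z_j=g_jz/T_j$ satisfy $i(z_j,u_*)\to u_0\cdot z$ and $i(z_j,\lambda)\to0$. They are bounded because $(u_*,\lambda)$ fills. Unique ergodicity then gives $z_j\to(u_0\cdot z)\lambda$.

Thus the convex functions $T_j^{-1}\ell\circ g_j$ converge pointwise on $V$ to the linear function $z\mapsto\ell(\lambda)\,u_0\cdot z$. Their subgradients therefore converge to $\ell(\lambda)u_0\in U$, uniformly on compact subsets of $V$. For large $j$, it follows that $\ell\circ g_j$ is adapted and $\lambda\in g_jV_0$. This proves the claim.

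Apply §6.1 to the adapted functions $\ell\circ g$, and use a partition of unity. This gives (12) for all $b$ whose support in $\mathcal{PML}$ lies in $\Omega$. Any continuous $b$ is an $L^1(m)$-limit of such functions $b'$. Lemma 2, applied to $|b-b'|$, then gives (12) in general.

### 6.3. Conclusion

Combining (12) with Lemma 2 gives
$$\sum_{\gamma\in\mathcal O}b(\gamma)\,\varphi\Big(\frac{\ell(\gamma)-L}{h}\Big)=\Big(d\rho\int\varphi\int b\,dm+o(1)\Big)hL^{d-1}.$$
For $b\ge0$, approximate $1_{(0,1]}$ from above and below by functions $\varphi$. This proves (b) for such $b$, and hence for all $b$ by linearity.

If (a) failed, it would fail along a sequence with $L,h\to\infty$. After passing to a subsequence, either $h/L\to0$ or $h/L$ is bounded below. The first case contradicts (b) with $b=1$. The second contradicts $N(L)\sim cL^d$. ∎
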